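\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Extrapolation of Enflo type and Markov convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a metric space has non-trivial Enflo type if and only if it does not contain the Hamming cubes uniformly. More precisely, the weakest type inequality, that of Gromov, on a cube of one fixed dimension extrapolates to Enflo's inequality in all dimensions and for all moments. It follows that Enflo type $p$ implies Enflo type $q$ for $1\le q<p$, and that the notions of type of Enflo, Gromov and Bourgain--Milman--Wolfson define the same critical exponent in $[1,2]$. If this exponent is $p<2$, then the space contains $\{0,1\}^n\subseteq\ell_p^n$ with distortion $n^{o(1)}$. In contrast to the Maurey--Pisier theorem for Banach spaces, bounded distortion can fail. We also show that every Markov $p$-convex metric space is Markov $q$-convex for $q>p$.
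\end{abstract}

\section{Introduction}

A metric space $(M,d)$ has Enflo type $p$ \cite{Enf} if there is a constant $T$ such that
\begin{equation}\label{eq:enflo}
 \E\, d\big(f(x),f(x+\one)\big)^p\le T^p\sum_{i=1}^n\E\, d\big(f(x),f(x+e_i)\big)^p
\end{equation}
for all $n$ and all $f:\{0,1\}^n\to M$. Here $x$ is uniformly distributed, $\one=(1,\dots,1)$, and addition is modulo $2$. Two variants were introduced by Gromov \cite{Gro} and by Bourgain, Milman and Wolfson \cite{BMW}; see \cite{Naor} for a survey.

For Banach spaces these notions are well understood. Up to an arbitrarily small loss in the exponent they agree with Rademacher type \cite{BMW,Pis}, and for Enflo type there is no loss (\cite{IHV}, see also \cite{Are}). Consequently (\ref{eq:enflo}) extrapolates from $p$ to all $q\in[1,p)$. By the Maurey--Pisier theorem \cite{MP}, the critical exponent is read off from the spaces $\ell_p^n$ that the Banach space contains. For a general metric space, the theorem of \cite{BMW} says that the variant of type defined there is non-trivial exactly when $M$ does not contain the Hamming cubes uniformly. This leaves three questions.
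\begin{enumerate}[(Q1)]
\item Does the absence of Hamming cubes imply non-trivial \emph{Enflo} type?
\item Does Enflo type $p$ imply Enflo type $q$ for $q<p$, and do the three notions of type have the same critical exponent?
\item Is there a Maurey--Pisier theorem for critical exponents other than $1$?
\end{enumerate}
To our knowledge they have been open for general metric spaces. The purpose of this paper is to answer them, together with the counterpart of (Q2) for Markov convexity \cite{LNP,MN}, the metric form of martingale cotype.

Section \ref{sec:examples} contains two examples which delimit the results. Example \ref{ex:line} shows that extrapolation can go in one direction only. Example \ref{ex:oscillating} is a space with critical exponent $p\in(1,2)$ which does not contain the cubes $\{0,1\}^n\subseteq\ell_p^n$ uniformly.

In Section \ref{sec:maurey} we extrapolate Markov convexity \emph{upwards}. Theorem \ref{thm:markov} states that Markov $p$-convexity implies Markov $q$-convexity for $q>p$. For Banach spaces this follows from the renorming theorem of Mendel and Naor \cite{MN}.

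In Section \ref{sec:enflo} we extrapolate type \emph{downwards}. The main result is Theorem \ref{thm:main}. Let $1\le q\le2$ and suppose that, for a single $k$ and some $\theta<1$, every $k$-dimensional cube in $M$ has a diagonal that is at most $\theta k^{1/q}$ times as long as its longest edge. Then $M$ has Enflo type $q$, and the inequality holds with every moment $r\ge1$. Corollaries \ref{cor:cubes}, \ref{cor:three} and \ref{cor:monotone} answer (Q1) and (Q2) affirmatively. Theorem \ref{thm:MP} answers (Q3): if the critical exponent is $p<2$, then $\{0,1\}^n\subseteq \ell_p^n$ embeds into $M$ with distortion $n^{o(1)}$. The distortion is bounded if the exponent is attained. We do not compare the three notions of type at the critical exponent itself.

The usual way to change an exponent is to truncate or rescale the function, and a metric target allows neither. Geiss and M\"uller \cite{GM} met a similar obstacle for rearrangements of the vector valued Haar system, where the lattice structure behind the scalar theory is missing. They obtained one-sided extrapolation theorems by working on the index set, in two ways, and we adapt one of them. The first combines Maurey's predictable weights \cite{Mau} with a maximal inequality for these weights. This is the scheme of Section \ref{sec:maurey}, where the weights act by stopping the process. The second splits the index set into blocks on which the coefficients can be replaced by a single number, and sums the blocks by a packing condition. The argument of Section \ref{sec:enflo} loosely resembles this. Our blocks are random, and it is Talagrand's scalar inequality \cite{Tal} that makes the length of an edge across a block almost constant. Grouping coordinates into blocks already occurs in \cite{BMW}. Scalar concentration has also been used to change the moment in Poincar\'e inequalities on expanders, see \cite{Mat} and, for metric targets, \cite{ADTT}.

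\section{Preliminaries}

Metric spaces have at least two points. We equip $Q_n:=\{0,1\}^n$ with the uniform probability and write $\|\cdot\|_r$ for the norm of $L^r(Q_n)$. The Hamming distance is $|x-y|$, and $Q_n^p$ denotes $Q_n$ with the metric $|x-y|^{1/p}$ inherited from $\ell_p^n$. The infimal bi-Lipschitz distortion of an embedding of $Y$ into $M$ is $c_M(Y)\in[1,\infty]$. A \emph{random set of density $t$} contains each index independently with probability $t$.

\paragraph{Three notions of type.}
For $f:Q_n\to M$ let
\[ \diag f(x):=d\big(f(x),f(x+\one)\big),\qquad d_if(x):=d\big(f(x),f(x+e_i)\big), \]
and $\nabla_qf:=(\sum_i (d_if)^q)^{1/q}$. Let $g_k=g_k(M)\in[1,k]$ be the least constant such that
\[ \min_{u}\diag F(u)\le g_k\max_{i,u}d_iF(u)\qquad\text{for all }F:Q_k\to M. \]
For $p\ge 1$, the space $M$ has
\begin{itemize}
\item \emph{Enflo type $p$} if $\|\diag f\|_p\le T\|\nabla_pf\|_p$,
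\item \emph{BMW type $p$}, where $p\le2$, if $\|\diag f\|_2\le Tn^{1/p-1/2}\|\nabla_2f\|_2$,
\item \emph{Gromov type $p$} if $g_n\le Tn^{1/p}$,
\end{itemize}
with $T$ independent of $n$ and $f$. Each of the first two properties implies the third, and all three hold for $p=1$. We let $p(M)$ be the supremum of the $p$ for which $M$ has Enflo type $p$. The definition of $g_n$ gives
\begin{equation}\label{eq:lower}
 c_M(Q_n^s)\ge n^{1/s}/g_n\qquad (s\ge1).
\end{equation}

\paragraph{Talagrand's inequality.}
For every $r\in[1,\infty)$ there is a constant $\tau_r$ such that
\begin{equation}\label{eq:tal}
 \|\psi-\E\psi\|_r\le\tau_r\|\nabla_2\psi\|_r
\end{equation}
for all $n$ and all $\psi:Q_n\to\R$; see \cite{Tal} and \cite{BL}.

\paragraph{Markov convexity.}
Let $(Z_t)_{t=0}^N$ be an $M$-valued process on a countable probability space, adapted to a filtration $(\F_t)_{t=0}^N$, and let $D_t:=d(Z_{t-1},Z_t)$. Let $\cI$ be the set of all intervals of integers $I=(s,s+2^k]\subseteq(0,N]$ with $k\ge0$. For $I=(s,t]\in\cI$ put $\F_I:=\F_s$. Let $\widetilde Z^I$ be such that $Z$ and $\widetilde Z^I$ are conditionally independent and identically distributed given $\F_I$, and set
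\[ \beta_I:=d(Z_t,\widetilde Z^I_t)/|I|. \]
The space $M$ is \emph{Markov $p$-convex} if
\begin{equation}\label{eq:markov}
 \sum_{I\in\cI}\E\beta_I^p\le\Pi^p\sum_{t=1}^N\E D_t^p
\end{equation}
for all such processes, and $\Pi_p(M)$ is the least $\Pi$. In \cite{LNP,MN} the process is a function of a Markov chain indexed by $\Z$, whose state space we take to be countable. This gives the same constant. Indeed, $Z_t$ is a function of the Markov chain formed by $t$ and the current atom of $\F_t$, and it can be frozen outside $[0,N]$. Conversely, the sums over $\Z$ are increasing limits of sums over finite time intervals.

\section{Two examples}\label{sec:examples}

The first example concerns the direction and the range of the extrapolation.

\begin{example}\label{ex:line}\rm
\begin{enumerate}[(i)]
\item The real line satisfies $g_k=1$ for all $k$, but has no Enflo type $q>2$.
\item For $1<p<2$ the space $\ell_p$ has Enflo type $p$ and no larger Enflo type. For $p>2$ it is Markov $p$-convex, and not Markov $q$-convex for $q<p$.
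\end{enumerate}
\end{example}

\begin{proof}
(i) Let $F:Q_k\to\R$ have edges of length at most $1$. Along a path from $0$ to $\one$ the function $F(u)-F(u+\one)$ changes sign and has steps of size at most $2$. So its modulus is at most $1$ somewhere. For $f(x)=|x|$ on $Q_n$ we have $\|\diag f\|_2=n^{1/2}$ and $\nabla_qf=n^{1/q}$.

(ii) For Banach spaces, Enflo type is Rademacher type \cite{IHV}, and Markov $p$-convexity is the existence of an equivalent $p$-uniformly convex norm \cite{MN}.
\end{proof}

The second example shows that the Maurey--Pisier theorem does not carry over literally.

\begin{example}\label{ex:oscillating}\rm
For every $p\in(1,2)$ there is a metric space $M$ with $p(M)=p$ and $c_M(Q_n^p)\to\infty$.
\end{example}

\begin{proof}
(a) Let $\varepsilon:=(1-1/p)/4$ and
\[ h(u):=\varepsilon\sum_{j\ge1}2^j\big(\cos(2\pi 8^{-j}u)-1\big),\qquad
   \omega(t):=t^{1/p}e^{h(\log t)},\qquad\omega(0):=0. \]
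Then $|h'|<1-1/p<1/p$. Estimating the $j$-th term by $2^j\min(2,2\pi8^{-j}|u-v|)$ gives $|h(u)-h(v)|\le C|u-v|^{1/3}$. Moreover,
\begin{equation}\label{eq:drop}
 h(u)-h(u+8^j/2)\ge\varepsilon2^j(2-\pi/3)\ge\varepsilon2^{j-1}\qquad\text{for }u\in8^j\Z,
\end{equation}
because the terms with index less than $j$ cancel, and those with larger index change by at most $\varepsilon2^j\pi/3$ in total. The function $\omega$ increases and $\omega(t)/t$ decreases. Hence $d(x,y):=\omega(|x-y|)$ is a metric on the set $M$ of finitely supported $0$-$1$ sequences.

If $1\le q<p$, then $\omega(t)^q/t\le C_q\,\omega(s)^q/s$ for $0<s\le t$, and so $\omega(\sum t_i)^q\le C_q\sum\omega(t_i)^q$. Applied along a path from $x$ to $x+\one$, this yields Enflo type $q$. The inclusion $Q_n\to M$ has edges $1$ and diagonals $n^{1/p+o(1)}$, which excludes every type $q>p$.

(b) Fix $D$ and choose $j$ with $8D<\exp(\varepsilon2^{j-1})$. Suppose that $n$ is large and that $F:Q_n\to M$ satisfies
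\[ \lambda|x-y|^{1/p}\le d(F(x),F(y))\le D\lambda|x-y|^{1/p}. \]
The numbers $a_l:=\max_{|x-y|=l}|F(x)-F(y)|$ are subadditive in $l$ and satisfy $\lambda l^{1/p}\le\omega(a_l)\le D\lambda l^{1/p}$. Let $u$ be the least multiple of $8^j$ with $u\ge\log a_1$. If $a_l<e^u$, then $\omega(a_l)\le e^{8^j}\omega(a_1)$ and therefore $l\le(De^{8^j})^p$. So there is a least $l$ with $a_l\ge e^u$. It is bounded independently of $n$, and $a_l\le2e^u$. Put $m:=\lceil e^{8^j/2}\rceil$. By (\ref{eq:drop}) and $|h'|\le1$,
\[ h(\log a_l)-h(\log (ma_l))\ge\varepsilon2^{j-1}-\log8>\log D. \]
For $n\ge ml$ we arrive at the contradiction
\[ \lambda(ml)^{1/p}\le\omega(a_{ml})\le\omega(ma_l)<m^{1/p}\omega(a_l)/D\le\lambda(ml)^{1/p}.\qedhere \]
\end{proof}

\section{Predictable weights and Markov convexity}\label{sec:maurey}

By Example \ref{ex:line}, the exponent in (\ref{eq:markov}) cannot be lowered. We show that it can always be raised.

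\begin{theorem}\label{thm:markov}
For $1<p<q<\infty$ there is a constant $c(p,q)$ such that every metric space satisfies
\[ \Pi_q(M)^q\le c(p,q)\big(1+\Pi_p(M)^p\big). \]
\end{theorem}

We first note a consequence.

\begin{cor}
Let $1<p\le q<\infty$. If $M$ is Markov $p$-convex, then its powers $M^n$ with the $\ell_q$-product metric are Markov $q$-convex, uniformly in $n$.
\end{cor}

\begin{proof}
Add the inequalities (\ref{eq:markov}) with exponent $q$ over the coordinates.
\end{proof}

In Maurey's method the increments of a martingale are divided by a predictable weight. The next proposition replaces this division.

\begin{prop}\label{prop:weights}
Let $w_I\ge0$ be $\F_I$-measurable for $I\in\cI$, and let $\gamma_t:=\max_{I\ni t}w_I$. Then
\[ \sum_{I\in\cI}\E\,w_I\beta_I^p\le\Pi_p(M)^p\sum_{t=1}^N\E\,\gamma_tD_t^p. \]
\end{prop}

\begin{proof}
Fix $\lambda>0$. Put $B_I:=\{w_I>\lambda\}$, $A_t:=\{\gamma_t>\lambda\}\in\F_{t-1}$ and $A_0:=\emptyset$. For $0\le j<N$ define a stopping time $\sigma_j$ with values in $\{j,\dots,N\}$ by
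\[ \{\sigma_j\ge t\}:=A_j^c\cap A_{j+1}\cap\dots\cap A_t\qquad(j<t\le N). \]
For fixed $t$, these events with $0\le j<t$ form a partition of $A_t$.

We apply (\ref{eq:markov}) to each stopped process $(Z_{t\wedge\sigma_j})_{t=j}^N$ and sum over $j$. The right-hand sides add up to $\Pi_p(M)^p\sum_t\E 1_{A_t}D_t^p$. For the left-hand sides, let $I=(s,t]$. Since $B_I\subseteq A_{s+1}\cap\dots\cap A_t$, the event $B_I$ is the disjoint union of the events $B_I\cap\{\sigma_j\ge s+1\}$ with $j\le s$, and on the $j$-th of them $\sigma_j\ge t$. These events belong to $\F_s$. So on the $j$-th event the $j$-th stopped process and its conditional copy agree with $Z$ and $\widetilde Z^I$ at time $t$. Consequently
\[ \sum_I\E1_{B_I}\beta_I^p\le\Pi_p(M)^p\sum_t\E1_{A_t}D_t^p, \]
and we integrate over $\lambda$.
\end{proof}

The weights will be powers of the expected speed of the process. Let
\[ a_I:=\frac1{|I|}\sum_{t\in I}D_t\qquad\text{and}\qquad m_I:=\E(a_I|\F_I). \]
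The following lemma does not involve the geometry of $M$. Its second part is a scalar variant of the telescoping argument in \cite[Section 2]{MN}.

\begin{lemma}\label{lem:speed}
Let $1<q<\infty$ and $\Delta:=\sum_t\E D_t^q<\infty$. Then
\[ \text{\rm(i)}\quad\sum_t\E\max_{I\ni t}m_I^q\le c(q)\Delta,\qquad
   \text{\rm(ii)}\quad\sum_{I\in\cI}\E\, a_I^q1_{\{a_I>4m_I\}}\le c(q)\Delta. \]
\end{lemma}

\begin{proof}
(i) With $D_t^*:=\max_{I\ni t}a_I$ we have $\max_{I\ni t}m_I\le\max_s\E(D^*_t|\F_s)$. Use Doob's inequality for each $t$, and then the Hardy--Littlewood inequality on $\Z$ along each path.

(ii) For $a,b\ge0$ let $J(a,b):=\frac12(a^q+b^q)-(\frac{a+b}2)^q\ge0$. By strict convexity and homogeneity there is $\kappa=\kappa(q)>0$ such that
\[ J(a,b)\ge\kappa\max(a,b)^q\qquad\text{whenever }\max(a,b)\ge\tfrac43\min(a,b). \]
Put $D_t:=0$ outside $(0,N]$, so that $a_I$ is defined for every finite interval $I\subseteq\Z$, and let $I^-:=I-|I|$.

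Fix $I\in\cI$ and condition on an atom of $\F_I$. There $b:=a_{I^-}$ and $m:=m_I$ are constant, and we write $a:=a_I$. If $b\le3m$, then $a^q1_{\{a>4m\}}\le J(a,b)/\kappa$. If $b>3m$, then $a\le2m\le\frac23b$ with probability at least $1/2$, so that $b^q\le2\E J(a,b)/\kappa$. We also have $a^q\le2^qb^q+J(a,b)/\kappa$. In both cases,
\[ \E\,a^q1_{\{a>4m\}}\le\frac{2^{q+1}+1}{\kappa}\,\E J(a,b). \]
Let $\Sigma_k$ be the sum of $a_I^q$ over all intervals $I\subseteq\Z$ of length $2^k$. Since $a_{I^-\cup I}=(a_{I^-}+a_I)/2$, the sum of $J(a_I,a_{I^-})$ over these intervals is $\Sigma_k-\Sigma_{k+1}$. The sum over $k$ is at most $\Sigma_0=\sum_tD_t^q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markov}]
We may assume $\Delta<\infty$. Let $\widetilde a_I$ be the average speed of $\widetilde Z^I$ on $I$. The triangle inequality gives $\beta_I\le a_I+\widetilde a_I$. Distinguishing whether or not $\max(a_I,\widetilde a_I)\le4m_I$, we obtain
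\[ \E\beta_I^q\le8^{q-p}\,\E\,m_I^{q-p}\beta_I^p+2^{q+1}\,\E\,a_I^q1_{\{a_I>4m_I\}}. \]
The last terms are summed by Lemma \ref{lem:speed}(ii). For the first terms we use Proposition \ref{prop:weights} with $w_I=m_I^{q-p}$, H\"older's inequality and Lemma \ref{lem:speed}(i):
\[ \sum_I\E\,m_I^{q-p}\beta_I^p\le\Pi_p(M)^p\,\Delta^{p/q}\Big(\sum_t\E\max_{I\ni t}m_I^q\Big)^{1-p/q}
   \le c(q)^{1-p/q}\,\Pi_p(M)^p\,\Delta.\qedhere \]
\end{proof}

\section{Random blocks and Enflo type}\label{sec:enflo}

A cube cannot be stopped like a process, so in this section we decompose its set of coordinates. The hypothesis of the main theorem involves one dimension only, and only the longest edge of a cube. The restriction $q\le2$ is necessary by Example \ref{ex:line}.

\begin{theorem}\label{thm:main}
Let $M$ be a metric space and $1\le q\le2$. Assume that
\[ \theta:=g_k(M)\,k^{-1/q}<1\qquad\text{for some }k\ge2. \]
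Then for all $r\in[1,\infty)$, all $n$ and all $f:Q_n\to M$,
\[ \|\diag f\|_r\le\Big(\frac{(k+1)4^{k+1}\tau_1}{1-\theta}+4\tau_r\Big)\|\nabla_qf\|_r. \]
In particular, $M$ has Enflo type $q$.
\end{theorem}

We postpone the proof and answer (Q1) and (Q2) first.

\begin{cor}\label{cor:cubes}
For a metric space $M$ the following are equivalent:
\begin{enumerate}[{\rm(i)}]
\item $M$ has Enflo type $p$ for some $p>1$.
\item $\sup_kc_M(Q_k^1)=\infty$.
\item $c_M(Q_k^1)>1$ for some $k$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{eq:lower}), (i) implies (ii), and (ii) clearly implies (iii). Suppose that $F:Q_k\to M$ has edges at most $\lambda>0$ and diagonals at least $(k-\delta)\lambda$, where $0<\delta<1$. Every $v$ lies on a shortest path from $u$ to $u+\one$, so
\[ (|u-v|-\delta)\lambda\le d(F(u),F(v))\le|u-v|\lambda. \]
Hence $c_M(Q_k^1)\le1/(1-\delta)$. Thus (iii) forces $g_k<k$, and Theorem \ref{thm:main} applies to some $q>1$.
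\end{proof}

\begin{cor}\label{cor:three}
Let $1\le q<p\le2$. If $M$ has Enflo, BMW or Gromov type $p$, then it has type $q$ in all three senses. Moreover, with the convention $1/0=\infty$,
\[ \min\big(p(M),2\big)=\min\Big(\sup_{k\ge2}\frac{\log k}{\log g_k},\,2\Big). \]
\end{cor}

\begin{proof}
Each assumption gives $g_k\le Tk^{1/p}<k^{1/q}$ for large $k$. Apply Theorem \ref{thm:main} with $r=q$ and with $r=2$, and note that $\nabla_qf\le n^{1/q-1/2}\nabla_2f$. In the formula, ``$\ge$'' is Theorem \ref{thm:main}, and ``$\le$'' holds because Enflo type implies Gromov type.
\end{proof}

Metric spaces can have Enflo type larger than $2$. We reduce this case to the previous one by a chain argument of the kind used in \cite{Fri,TW}.

\begin{cor}\label{cor:monotone}
Let $1\le q<p<\infty$. Every metric space of Enflo type $p$ has Enflo type $q$.
\end{cor}

\begin{proof}
(a) If $q\le2$, then Theorem \ref{thm:main} applies, since $g_k\le Tk^{1/p}<k^{1/q}$ for large $k$.

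(b) Let $q>2$, and let $y_0,\dots,y_m\in M$ be a chain with steps at most $\delta$. Put $n:=4m^2$ and $f(x):=y_{j(x)}$, where $j(x)$ is the point of $[0,m]$ nearest to $|x|-n/2$. The event $|x|\ge n/2+m$ has positive probability, which by the central limit theorem is bounded below uniformly in $m$. On this event $\diag f=d(y_0,y_m)$. So Enflo type $p$ gives
\begin{equation}\label{eq:chain}
 d(y_0,y_m)\le T'm^{2/p}\delta
\end{equation}
with $T'$ independent of the chain.

Let $s:=q/2<p/2$ and fix $k\ge2$ with $T'(2k)^{2/p}\le k^{1/s}$. We show by induction on $m$ that every chain satisfies
\[ d(y_0,y_m)^s\le k\Sigma,\qquad\text{where }\Sigma:=\sum_{i=1}^md(y_{i-1},y_i)^s. \]
Assume $m\ge2$ and $\Sigma>0$. Take the longest initial subchain whose sum is at most $\Sigma/k$, then one link, and repeat. A subchain and the following link together carry more than $\Sigma/k$, so this produces at most $2k$ pieces. The subchains are proper. By the induction hypothesis, the endpoints of each piece are therefore at distance at most $\Sigma^{1/s}$. Now (\ref{eq:chain}) gives the claim.

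The infimum $\rho(y,y')$ of $\Sigma$ over all chains from $y$ to $y'$ is thus a metric with $\rho\le d^s\le k\rho$. The space $(M,\rho)$ has Enflo type $p/s>2$, hence Enflo type $2$ by (a). This means that $(M,d)$ has Enflo type $2s=q$.
\end{proof}

We turn to the proof of Theorem \ref{thm:main}. The \emph{profile} of $f:Q_n\to M$ is
\[ \phi_f(t):=\E\,d\big(f(x),f(x+\one_S)\big)\qquad(0\le t\le1), \]
where $x$ is uniform and $S$ is an independent random set of density $t$. Thus $\phi_f(1)=\|\diag f\|_1$. Flipping the coordinates in $S$ one at a time shows that
\begin{equation}\label{eq:small}
 \phi_f(t)\le t\sum_i\|d_if\|_1.
\end{equation}
For a block $W\subseteq\{1,\dots,n\}$ and $z\in Q_n$ we define $f_{W,z}:\{0,1\}^W\to M$ by $f_{W,z}(y):=f(z+y)$, with $y$ extended by zero. Let $z$ be uniform and let $W$ be an independent random set of density $t$. Then
\begin{equation}\label{eq:packing}
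 \E\,\phi_{f_{W,z}}(a)=\phi_f(at)\qquad\text{and}\qquad
 \E\,\|\nabla_qf_{W,z}\|_1\le t^{1/q}\|\nabla_qf\|_1 .
\end{equation}
The identity holds because a random subset of density $a$ of $W$ has density $at$. The inequality is our packing condition. It follows from Jensen's inequality and $\E_W\sum_{i\in W}d_if(x)^q=t\,\nabla_qf(x)^q$.

The next lemma shows that the distance across a block is almost constant.

\begin{lemma}\label{lem:concentration}
For $x$ and $S$ as in the definition of $\phi_f(t)$, and $1\le r<\infty$,
\[ \Big(\E\big|d\big(f(x),f(x+\one_S)\big)-\phi_f(t)\big|^r\Big)^{1/r}\le4\tau_r\|\nabla_2f\|_r. \]
\end{lemma}

\begin{proof}
Let $y:=x+\one_S$. The pairs $\xi_i:=(x_i,y_i)$ are independent, and we put $\psi(\xi):=d(f(x),f(y))$. Let $\xi'$ be an independent copy of $\xi$. For $u\in Q_n$ let $\xi^u$ arise from $\xi$ by substituting $\xi_i'$ for $\xi_i$ whenever $u_i=1$. For fixed $\xi,\xi'$, inequality (\ref{eq:tal}) applied to $H(u):=\psi(\xi^u)$ gives
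\[ \|H(\cdot)-H(\cdot+\one)\|_r\le2\tau_r\|\nabla_2H\|_r. \]
We take $r$-th powers and integrate over $\xi,\xi'$. For each $u$ the pair $(\xi^u,\xi^{u+\one})$ has the law of $(\xi,\xi')$. Together with Jensen's inequality this yields
\[ \E|\psi-\E\psi|^r\le\E|\psi(\xi)-\psi(\xi')|^r
   \le(2\tau_r)^r\,\E\Big(\sum_i|\psi(\xi)-\psi(\xi^{e_i})|^2\Big)^{r/2}. \]
Finally $|\psi(\xi)-\psi(\xi^{e_i})|\le d_if(x)+d_if(y)$, and both $x$ and $y$ are uniform.
\end{proof}

This produces cubes in $M$ in which every distance is prescribed, up to an error that does not depend on $n$.

\begin{prop}\label{prop:blocks}
Let $k\ge2$, $C_k:=4^{k+1}\tau_1$ and $f:Q_n\to M$. There is a map $F:Q_k\to M$ such that
\begin{equation}\label{eq:model}
 \Big|d\big(F(u),F(v)\big)-\phi_f\Big(\frac{|u-v|}k\Big)\Big|\le C_k\|\nabla_2f\|_1
 \qquad\text{for all }u,v\in Q_k.
\end{equation}
Consequently
\begin{equation}\label{eq:step}
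 \phi_f(1)\le g_k\,\phi_f(1/k)+(k+1)C_k\|\nabla_2f\|_1.
\end{equation}
\end{prop}

\begin{proof}
Assign each index independently and uniformly to one of $k$ blocks $S_1,\dots,S_k$. Let $x$ be uniform and independent of the blocks, and put
\[ x^u:=x+\sum_{j=1}^ku_j\one_{S_j},\qquad F(u):=f(x^u). \]
For fixed $u,v$, the point $x^u$ is uniform and independent of the blocks. Also $x^v=x^u+\one_S$,where $S$ is a random set of density $|u-v|/k$. By Lemma \ref{lem:concentration}, the left-hand side of (\ref{eq:model}) has expectation at most $4\tau_1\|\nabla_2f\|_1$. There are $4^k$ pairs $(u,v)$, so for some realization the sum of all these errors is at most $\eta:=C_k\|\nabla_2f\|_1$. This proves (\ref{eq:model}).

The diagonals of this $F$ are at least $\phi_f(1)-\eta$, and its edges are at most $\phi_f(1/k)+\eta$. Since $g_k\le k$, we get (\ref{eq:step}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
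Apply (\ref{eq:step}) to $f_{W,z}$, for which it is trivial if $W=\emptyset$, and average over $z$ and over $W$ of density $t$. From $\nabla_2\le\nabla_q$ and (\ref{eq:packing}) we obtain
\[ \phi_f(t)\le g_k\,\phi_f(t/k)+(k+1)C_k\,t^{1/q}\|\nabla_qf\|_1\qquad(0<t\le1). \]
Using this for $t=1,k^{-1},\dots,k^{1-L}$ gives
\[ \phi_f(1)\le g_k^L\,\phi_f(k^{-L})+(k+1)C_k\|\nabla_qf\|_1\sum_{j=0}^{L-1}\theta^j. \]
By (\ref{eq:small}) and $g_k<k$, the first term tends to zero as $L\to\infty$. Hence
\[ \|\diag f\|_1\le\frac{(k+1)C_k}{1-\theta}\|\nabla_qf\|_1. \]
Lemma \ref{lem:concentration} with $t=1$ gives $\|\diag f\|_r\le\|\diag f\|_1+4\tau_r\|\nabla_2f\|_r$, which completes the proof.
\end{proof}

Our last result is the metric Maurey--Pisier theorem asked for in (Q3). The case $p(M)=1$ is contained in Corollary \ref{cor:cubes}, with distortion $1$. The real line shows that $p(M)=2$ has to be excluded. By Example \ref{ex:oscillating}, $n^{o(1)}$ cannot be replaced by a constant.

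\begin{theorem}\label{thm:MP}
Let $M$ be a metric space with $p:=p(M)<2$. Then
\begin{equation}\label{eq:MP}
 c_M(Q_n^p)\le16\max_{m\le2n}\frac{g_m(M)}{m^{1/p}}\qquad\text{for all }n.
\end{equation}
In particular $c_M(Q_n^p)=n^{o(1)}$, and $p$ is the smallest exponent in $[1,2]$ with this property. If $M$ has Enflo, BMW or Gromov type $p$, then $\sup_nc_M(Q_n^p)<\infty$.
\end{theorem}

\begin{proof}
(a) For every $f$ and $0\le a\le t\le1/2$ we have
\begin{equation}\label{eq:mono}
 \phi_f(a)\le2\phi_f(t).
\end{equation}
To see this, put each index independently into $A\cap B$, $A\setminus B$ or $B\setminus A$ with probabilities $t-a/2$, $a/2$ and $a/2$. Then $A$ and $B$ have density $t$, and $A\triangle B$ has density $a$. Now apply the triangle inequality to $f(x+\one_A)$, $f(x)$ and $f(x+\one_B)$.

(b) Fix $s\in(p,2]$. Let $K_N\le N$ be the least constant such that $\|\diag f\|_1\le K_N\|\nabla_sf\|_1$ for all maps $f$ from cubes of dimension at most $N$ into $M$. If the increasing sequence $(K_N)$ were bounded, then $M$ would have Gromov type $s$, and $p(M)\ge s$ by Corollary \ref{cor:three}. So $K_N\to\infty$. Choose such a map $f=f_N$ with
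\[ R:=\phi_f(1)>\tfrac12K_N\|\nabla_sf\|_1. \]
The definition of $K_N$ also applies to the maps $f_{W,z}$. With (\ref{eq:packing}) we get
\begin{equation}\label{eq:extremal}
 \phi_f(t)\le2t^{1/s}R\quad(0\le t\le1)\qquad\text{and}\qquad\|\nabla_2f\|_1\le2R/K_N.
\end{equation}

(c) Fix $n$, and let $G$ be the maximum in (\ref{eq:MP}). Let $t=l/(2n)$ with $1\le l\le n$, and let $m:=\lceil1/t\rceil$, so that $2\le m\le\min(2n,2/t)$. By (\ref{eq:extremal}), for large $N$ the error term in (\ref{eq:step}) with $k=m$ is at most $R/2$. Using (\ref{eq:mono}) we find
\[ R\le2g_m\phi_f(1/m)\le4g_m\phi_f(t)\le8G\,t^{-1/p}\phi_f(t). \]
Combined with (\ref{eq:extremal}), this gives
\[ \frac{1}{8G}\le\frac{\phi_f(t)}{R\,t^{1/p}}\le2(2n)^{1/p-1/s}. \]
Take $F:Q_{2n}\to M$ from Proposition \ref{prop:blocks} and restrict it to an $n$-dimensional face. The error in (\ref{eq:model}) is at most $2C_{2n}R/K_N$. Letting $N\to\infty$, we conclude that
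\[ c_M(Q_n^p)\le16G(2n)^{1/p-1/s}. \]
Now $s\downarrow p$ yields (\ref{eq:MP}).

(d) The space $M$ has Enflo type $q$ for every $q\in[1,p)$, and $g_m\le m$ in any case. Hence $g_m\le m^{1/p+o(1)}$, and (\ref{eq:MP}) gives $c_M(Q_n^p)=n^{o(1)}$. For $1\le s<p$, inequality (\ref{eq:lower}) gives $c_M(Q_n^s)\ge n^{1/s-1/p-o(1)}$. Finally, if $M$ has type $p$ in one of the three senses, then the right-hand side of (\ref{eq:MP}) is bounded.
\end{proof}

\end{document}
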